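\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Cal}{\operatorname{Cal}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tot}{\operatorname{tot}}

\begin{document}

\title[Iterated graphs and $C^0$-fragmentation]
{Iterated graphs and the failure of $C^0$-fragmentation for Hamiltonian diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Hamiltonian diffeomorphisms, fragmentation, $C^0$ symplectic topology, clean intersections}
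\subjclass[2020]{Primary 53D22; Secondary 53D12, 57S05}

\begin{abstract}
On a closed surface, every Hamiltonian diffeomorphism that is $C^0$-close to the identity
is a product of a bounded number of $C^0$-small Hamiltonian diffeomorphisms supported in discs.
We show that the analogous statement is false on every closed symplectic manifold of dimension
at least four. The obstruction is built from the mean action, the Calabi integral,
and spectral numbers that we control by an iterated graph construction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results} \label{s:intro}

\noindent
{\bf Fragmentation.}
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension~$2n$.
Fix a Riemannian distance~$d$, and measure the size of a diffeomorphism by
$$
\|\phi\| \,=\, \max_{x \in M} d(x,\phi(x)) .
$$
A {\it Darboux ball}\, is the interior of a symplectically embedded closed round ball.
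For an open set $U \subset M$ we write $\Ham(U)$ for the group of time-one maps
of Hamiltonians with compact support in~$U$.
Given a finite cover~$\cU$ of~$M$ by Darboux balls,
a {\it $\cU$-fragmentation}\, of $\phi \in \Ham(M)$ is a decomposition
\begin{equation} \label{e:frag}
\phi \,=\, \psi_m \cdots \psi_1, \qquad \psi_j \in \Ham(U_j), \quad U_j \in \cU .
\end{equation}
Banyaga~\cite{Ba78} proved that such a decomposition always exists.
His argument controls the number and the size of the factors if $\phi$ is $C^1$-close to the identity.

In $C^0$ symplectic topology one would like to have this control as soon as $\|\phi\|$ is small.
On surfaces it is available, by work of Le~Roux~\cite{LR10}, Entov--Polterovich--Py~\cite{EPP12},
Seyfaddini~\cite{Se13} and Serraille~\cite{Ser24} that has its roots in Fathi's paper~\cite{Fa80}.
This {\it $C^0$-fragmentation property}\, yields the $C^0$-continuity of the spectral norm
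on surfaces~\cite{Se13}.
It also shows that a homogeneous quasimorphism on the Hamiltonian group of a closed surface is $C^0$-continuous
if it vanishes on all maps supported in discs of small area~\cite{EPP12}.
Without the symplectic form, homeomorphisms have the corresponding property in all dimensions, by the theorem of Edwards--Kirby~\cite{EK71}.

\begin{question} \label{q}
Let $\dim M \geq 4$. Are there a cover~$\cU$ and a number~$m$ such that every $\phi \in \Ham(M)$
with $\|\phi\|$ small has a $\cU$-fragmentation into $m$~factors, whose sizes tend to zero with~$\|\phi\|$?
\end{question}

The answer is no for every~$M$, and it remains no if the number of factors is left free and only their total size is measured.

\begin{theorem} \label{t:main}
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension at least four,
and let $\cU$ be a finite cover of~$M$ by Darboux balls.
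There exists $\eps>0$ with the following property.
For all $\delta, T>0$ there is a smooth function $H \colon M \to \RR$ such that
\begin{itemize}
\item[(i)] its flow satisfies $\|\phi_H^t\| \leq \delta$ for all $t \in \RR$;

\smallskip
\item[(ii)] every $\cU$-fragmentation $\phi_H^1 = \psi_m \cdots \psi_1$ satisfies
$$
\max_j \|\psi_j \cdots \psi_1\| \geq \eps \qquad \mbox{or} \qquad \sum_j \|\psi_j\| \geq T .
$$
\end{itemize}
In particular, there are Hamiltonian diffeomorphisms arbitrarily $C^0$-close to the identity
all of whose $\cU$-fragmentations satisfy $\sum_j \|\psi_j\| \geq \eps$.
\end{theorem}

For the last assertion take $T=\eps$ and use $\|\psi\phi\| \leq \|\psi\|+\|\phi\|$.

There are two weaker forms of $C^0$-fragmentation.
In the first, one bounds the number of factors but not their size.
In the second, which is the one used in~\cite{EPP12}, the balls may in addition depend on~$\phi$.
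Both hold on surfaces, and both can fail in every higher dimension.

\begin{theorem} \label{t:improved}
Let $\dim M = 2n \geq 4$.
\begin{itemize}
\item[(i)]
Assume that $[\omega]$ and $c_1$ vanish on~$\pi_2(M)$.
Then for every~$\cU$, the least number of factors in a $\cU$-fragmentation
is unbounded on every $C^0$-neighbourhood of the identity in $\Ham(M)$.

\smallskip
\item[(ii)]
Assume that $M$ is a symplectic product of $n$ closed surfaces of genus at least two.
Then there is a homogeneous quasimorphism on $\Ham(M)$
that vanishes on $\Ham(U)$ for every simply connected open set~$U$
and is unbounded on every $C^0$-neighbourhood of the identity.
Hence the conclusion of~{\rm (i)} holds even if all simply connected open sets are allowed as~$U_j$.
\end{itemize}
\end{theorem}

\noindent
{\bf An obstruction from iterated graphs.}
Consider a Hamiltonian supported in a Darboux ball.
The mean value of its action is $n+1$ times the mean value of the Hamiltonian, up to an error of the size of its time-one map.
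Now consider a fast rotation of the small normal discs of a closed symplectic submanifold of codimension~$2k$.
This flow is $C^0$-small, and for it the ratio of the two mean values is close to~$k+1$.
If $n \geq 2$ we can take $k<n$.
Since both mean values are almost additive, this suggests that the rotation cannot be assembled from small maps supported in balls.

The gap in this argument is an additive constant.
A fragmentation of the rotation gives a loop of Hamiltonian diffeomorphisms,
and the action of this loop could absorb the discrepancy.
The spectral invariants of Hamiltonian Floer theory determine this action only up to areas of spheres.
We need invariants that see just a neighbourhood of the diagonal in $M \times M$ and still satisfy the triangle inequality.

Here we use an idea of Albers, Frauenfelder and Schlenk~\cite{AFS19}.
To study delay equations, they cut a loop into arcs and fold these into a single chord in a power of~$M$.
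The chord joins two Lagrangian submanifolds which are products of diagonals and which meet cleanly along the total diagonal,
so that Po\'zniak's work~\cite{Po99} applies.
A decomposition~\eqref{e:frag} also cuts every orbit into arcs.
To compare $\phi$, $\psi$ and $\psi\phi$ we take the version of their pair with six factors,
$$
\Delta^0 = \bigl\{ \bigl( (x,x),(y,y),(z,z) \bigr) \bigr\}, \qquad
\Delta^1 = \bigl\{ \bigl( (x,y),(y,z),(x,z) \bigr) \bigr\} .
$$
The product of the graphs of $\phi$, $\psi$ and $\psi\phi$ is close to~$\Delta^0$,
and it meets~$\Delta^1$ in the iterated graph $\{(x,\phi(x),\psi\phi(x))\}$, on which the action is constant.
Since $\Delta^0$ and $\Delta^1$ intersect cleanly, $\Delta^1$ can be straightened to a conormal bundle in~$T^*\Delta^0$,
and the triangle inequality follows. No assumption on $\pi_2(M)$ enters.

\medskip \noindent
{\bf Comparison with previous results.}
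The proofs of $C^0$-fragmentation on surfaces rest on extension lemmas for area preserving embeddings,
which use two-dimensional topology and Moser's argument.
In higher dimensions one has worked around the problem.
For instance, Buhovsky--Humili\`ere--Seyfaddini~\cite{BHS21} proved the $C^0$-continuity of the spectral norm
on symplectically aspherical manifolds without fragmenting.
To our knowledge, the literature does not decide any of the three forms of $C^0$-fragmentation
on a closed manifold of dimension greater than two.

Several of our tools are borrowed.
The factor $n+1$ comes from the classical formula for the Calabi invariant, see \cite[\S 10.3]{MS17}.
The form~$\kappa$ in Lemma~\ref{le:loop} is the one by which Solomon~\cite{So13} reads the Calabi invariant off a path of graphs.
The spectral numbers are Viterbo's~\cite{Vi92}, and Proposition~\ref{p:triangle} is a local version, on an arbitrary closed manifold,
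of his triangle inequality in~$\RR^{2n}$.
Lemma~\ref{le:shift} is Seyfaddini's shifting argument~\cite{Se12}, in a Lagrangian form like the one in~\cite{BHS22}.
Actions were estimated through a primitive of~$\omega$ on the universal cover by Polterovich~\cite{Pol02} and Gal--K\k{e}dra~\cite{GK11},
and quasimorphisms were obtained by averaging over orbits on hyperbolic surfaces by Py~\cite{Py06}, among others.
What is new is the obstruction that results from playing these invariants against each other near a symplectic submanifold.

\medskip
Section~\ref{s:graph} sets up the pair $\Delta^0,\Delta^1$.
In Section~\ref{s:action} we introduce the action function and a number $Z(H)$ that compares the two mean values,
and in Section~\ref{s:examples} we compute $Z$ for balls and for rotations.
Section~\ref{s:spectral} treats the spectral numbers.
Theorem~\ref{t:main} is proved in Section~\ref{s:proof}, and Theorem~\ref{t:improved} in Section~\ref{s:improvements}.


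\section{The iterated graph} \label{s:graph}

For a form $\eta$ on~$M$ we write $\eta'$ and $\eta''$ for its pullbacks under the first and the second projection $M \times M \to M$.
By Weinstein's neighbourhood theorem we can identify a neighbourhood~$W$ of the diagonal $\Delta \subset M \times M$
with an open disc bundle in~$T^*M$, such that $(x,x)$ is the zero covector at~$x$
and such that the canonical one-form $\lambda = p\,dq$ satisfies
$$
d\lambda \,=\, \omega'-\omega'' .
$$
Fix $\rho>0$, smaller than the injectivity radius of~$M$, with $\{ d(x,y) \leq \rho \} \subset W$.
If $(x,y)=(q,p)$ is a point of this compact set, then
\begin{equation} \label{e:chart}
|p| + d(q,x) \,\leq\, C\, d(x,y) .
\end{equation}
Here and below, $C$ denotes a constant that may change from line to line.
It may depend on $M$, on~$\cU$ and on auxiliary choices such as~$W$, but not on the Hamiltonians under discussion.

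The set
$$
Y \,=\, \bigl\{ (x,y,z) \in M^3 : d(x,y) < \tfrac \rho2, \; d(y,z) < \tfrac \rho2 \bigr\}
$$
deformation retracts to the total diagonal $\Delta^{\tot} = \{x=y=z\}$.
Let $\lambda_{12}$, $\lambda_{23}$, $\lambda_{13}$ be the pullbacks of~$\lambda$ under the three projections $Y \to W$.

\begin{lemma} \label{le:a}
There is a smooth function $a \colon Y \to \RR$ with
$$
da = \lambda_{12}+\lambda_{23}-\lambda_{13}, \qquad a(x,y,y)=0, \qquad |a(x,y,z)| \leq C\, d(y,z) .
$$
\end{lemma}

\begin{proof}
The one-form $\lambda_{12}+\lambda_{23}-\lambda_{13}$ is closed and bounded.
Its pullback to $Y \cap \{y=z\}$ is zero, since $\lambda$ vanishes along~$\Delta$.
This submanifold is a deformation retract of~$Y$, so there is a primitive~$a$ that vanishes on it.
The estimate follows by moving $z$ to~$y$ along the shortest geodesic.
\end{proof}

Put $Q=M^3$. We regard $W \times W \times W$ as an open subset of $T^*Q$, using the above identification on the first two factors
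and its composition with $(q,p) \mapsto (q,-p)$ on the third.
The canonical one-form $\lambda_Q$ of $T^*Q$ then restricts to $\lambda \oplus \lambda \oplus -\lambda$,
and the zero section is $\Delta^0 = \Delta \times \Delta \times \Delta$. Let
$$
\Delta^1 \,=\, \bigl\{ \bigl( (x,y),(y,z),(x,z) \bigr) : (x,y,z) \in Y \bigr\} \,\subset\, T^*Q .
$$
We identify $\Delta^1$ with~$Y$.

\begin{lemma} \label{le:clean}
The submanifold $\Delta^1$ is Lagrangian, with $\lambda_Q |_{\Delta^1} = da$.
It intersects the zero section~$\Delta^0$ cleanly along~$\Delta^{\tot}$.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{le:a} and $\dim Y = \dim Q$.
The point $((x,y),(y,z),(x,z))$ lies in~$\Delta^0$ exactly if $x=y=z$.
At such a point, the tangent vector $((u,v),(v,w),(u,w))$ of~$\Delta^1$ is tangent to~$\Delta^0$ exactly if $u=v=w$.
\end{proof}

Let $\nu^* \subset T^*Q$ be the conormal bundle of $\Delta^{\tot} \subset Q$.

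\begin{lemma} \label{le:straight}
There are a compactly supported Hamiltonian isotopy $\chi_s$ of~$T^*Q$, $s \in [0,1]$,
a smooth family of functions $g_s \colon T^*Q \to \RR$, and a neighbourhood~$\cN$ of the zero section
such that the following holds.
\begin{itemize}
\item[(i)]
$\chi_s^* \lambda_Q - \lambda_Q = dg_s$, and on the zero section $\chi_s = \id$ and $g_s=0$.

\smallskip
\item[(ii)]
If $w \in \cN$ and $\chi_1(w) \in \nu^*$, then $w \in \Delta^1$ and $g_1(w) = -a(w)$.
\end{itemize}
\end{lemma}

\begin{proof}
Po\'zniak's normal form \cite[Proposition~3.4.1]{Po99} states that near a compact clean intersection~$X$,
a pair of Lagrangians is symplectomorphic to the pair formed by the zero section of a cotangent bundle and the conormal bundle of~$X$.
By Lemma~\ref{le:clean}, and after composing with a cotangent lift,
we obtain a symplectomorphism~$\chi$ between two neighbourhoods of $\Delta^{\tot}$ in~$T^*Q$
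that is the identity on the zero section and takes $\Delta^1$ to~$\nu^*$.

Let $m_s(q,p)=(q,sp)$. For $s \in (0,1]$ the maps $m_s^{-1} \circ \chi \circ m_s$ are symplectic
and defined on a common neighbourhood of~$\Delta^{\tot}$.
Since $\chi$ is symplectic and fixes the zero section pointwise, its differential induces the identity on the normal bundle of the zero section.
The family therefore extends smoothly to $s=0$ by the identity.
Its generating vector field is symplectic and vanishes on the zero section.
On a fibrewise convex neighbourhood of~$\Delta^{\tot}$ it thus has a Hamiltonian that vanishes on the zero section together with its differential.
Multiply this Hamiltonian by a cut-off function equal to~$1$ near $\Delta^{\tot}$, and let $\chi_s$ be the resulting isotopy.
It fixes the zero section pointwise, and $\chi_1=\chi$ near $\Delta^{\tot}$.
The exact form $\chi_s^* \lambda_Q - \lambda_Q$ pulls back to zero on the zero section, so it has a primitive $g_s$ as in~(i).

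Choose an open neighbourhood $O$ of $\Delta^{\tot}$ for which $\chi_1^{-1}(\nu^*) \cap O = \Delta^1 \cap O$ and for which this set is connected.
Since $\lambda_Q$ pulls back to zero on~$\nu^*$, we have $d(a+g_1)=0$ on $\Delta^1 \cap O$.
Both functions vanish on~$\Delta^{\tot}$, so $g_1=-a$ on $\Delta^1 \cap O$.
The closed set $\chi_1^{-1}(\nu^*) \setminus O$ is disjoint from the zero section, and we let $\cN$ be its complement.
\end{proof}


\section{The action function} \label{s:action}

Hamiltonians $H \colon [0,1] \times M \to \RR$ are not normalized, and they may be piecewise smooth in time.
Our sign convention is $\iota_{X_H}\omega = -dH$. We put
$$
V = \int_M \omega^n, \qquad \Cal(H) = \int_0^1 \!\! \int_M H_t \,\omega^n\, dt .
$$
The concatenation $K * H$ generates the path that first follows $\phi_H^t$ and then $\phi_K^t \phi_H^1$.
All quantities below are invariant under reparametrization of time. Clearly $\Cal(K*H)=\Cal(K)+\Cal(H)$.

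Call $H$ {\it $r$-small}\, if $\|\phi_H^t\| < r$ for all $t \in [0,1]$.
For a $\rho$-small $H$ the graphs $\gamma_t(x) = (x,\phi_H^t(x))$ lie in~$W$, and we define
\begin{equation} \label{e:S}
S_t(x) \,=\, \int_0^t \Bigl( H_\tau(\phi_H^\tau(x)) + \lambda \bigl( \dot\gamma_\tau(x) \bigr) \Bigr)\, d\tau .
\end{equation}
Since $\dot\gamma_t = (0,X_H)$, Cartan's formula gives $dS_t = \gamma_t^*\lambda$.
If we view $\gamma$ and $S$ as maps on $[0,1] \times M$, this and~\eqref{e:S} say that
\begin{equation} \label{e:trace}
\gamma^*\lambda \,=\, dS - (H_t \circ \phi_H^t)\, dt .
\end{equation}
We call $S_H := S_1$ the {\it action function}\, of~$H$. The number that drives our argument is
$$
Z(H) \,=\, (n+1) \Cal(H) - \int_M S_H\, \omega^n .
$$

\begin{lemma} \label{le:add}
Let $H$ and $K$ be $\frac \rho2$-small, with time-one maps $\phi$ and~$\psi$. Then
\begin{equation} \label{e:add}
S_{K*H}(x) \,=\, S_H(x) + S_K(\phi(x)) - a \bigl( x,\phi(x),\psi\phi(x) \bigr) ,
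\end{equation}
and $|Z(K*H)-Z(K)-Z(H)| \leq C \|\psi\|$.
\end{lemma}

\begin{proof}
Along the path $t \mapsto (x,\phi(x),\phi_K^t\phi(x))$ in~$Y$ the form $\lambda_{12}$ vanishes, so $\lambda_{13} = \lambda_{23}-da$ there.
At the initial point $a=0$. Inserting this into~\eqref{e:S} gives~\eqref{e:add}.
Now integrate over~$M$, and use that $\phi$ preserves~$\omega^n$ and the estimate in Lemma~\ref{le:a}.
\end{proof}

\begin{lemma} \label{le:loop}
Let $H$ be $\rho$-small with $\phi_H^1=\id$. Then $S_H$ is a constant~$s$, and
$$
\Cal(H) = sV, \qquad Z(H) = nsV .
$$
\end{lemma}

\begin{proof}
We have $dS_H=\gamma_1^*\lambda=0$. Consider the closed $2n$-form
$$
\kappa \,=\, \sum_{i=0}^n (\omega')^i \wedge (\omega'')^{n-i}
$$
on~$W$. Since $d\lambda \wedge \kappa = (\omega')^{n+1}-(\omega'')^{n+1}=0$, the $(2n+1)$-form $\lambda \wedge \kappa$ is closed.
It is exact, because $W$ retracts to~$M$. As $\gamma_0=\gamma_1$, its pullback by $\gamma$ has integral zero over $[0,1] \times M$.
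The closed form $\gamma^*\kappa$ restricts to $(n+1)\,\omega^n$ on each slice $\{t\} \times M$.
By~\eqref{e:trace} and Stokes' theorem,
$$
0 \,=\, \int dS \wedge \gamma^*\kappa - \int (H_t \circ \phi_H^t)\, dt \wedge \gamma^*\kappa
\,=\, (n+1) \bigl( sV-\Cal(H) \bigr) .
$$
The formula for $Z(H)$ follows.
\end{proof}


\section{Balls and twists} \label{s:examples}

We shall use the following identity. If $\beta$ is a one-form on an open set $U \subset M$ and $K$ is a function with compact support in~$U$, then
\begin{equation} \label{e:parts}
\int_U \beta(X_K)\, \omega^n \,=\, -n \int_U K\, d\beta \wedge \omega^{n-1} .
\end{equation}
Indeed, contracting $\beta \wedge \omega^n=0$ with $X_K$ gives $\beta(X_K)\,\omega^n = -n\, \beta \wedge dK \wedge \omega^{n-1}$,
and one integrates by parts.

\begin{lemma} \label{le:ball}
Let $U \in \cU$. If $\psi \in \Ham(U)$ and $\|\psi\|$ is sufficiently small,
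then $\psi$ is the time-one map of a Hamiltonian~$K$ with compact support in~$U$ such that
$$
\max_t \|\phi_K^t\| \leq C\|\psi\| \qquad \mbox{and} \qquad |Z(K)| \leq C\|\psi\| .
$$
\end{lemma}

\begin{proof}
We may assume that $\psi \neq \id$. Identify $\overline U$ with a closed ball centred at $0 \in \RR^{2n}$.
On it, the Euclidean distance and $d$ are equivalent.
Let $\psi^t$ be any compactly supported Hamiltonian isotopy in~$U$ from the identity to~$\psi$.
For small $s_0>0$, first follow the isotopy $x \mapsto s_0\, \psi^t(x/s_0)$, $t \in [0,1]$,
and then $x \mapsto s\, \psi(x/s)$, $s \in [s_0,1]$.
If $s_0$ is small enough, no map in this path has a larger Euclidean displacement than~$\psi$.
The path is symplectic and compactly supported in a ball, so it is generated by a Hamiltonian~$K$ with compact support in~$U$.
This proves the first estimate.

Let $\beta$ be the standard primitive of $\omega$ on~$U$.
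Fix $r>0$ so small that the convex set $\{(x,y) \in U \times U : |x-y|<r\}$ lies in $\{d(x,y) < \rho\}$.
On this set $\lambda-\beta'+\beta''$ is closed and bounded, and it pulls back to zero on the diagonal. Hence
$$
\lambda \,=\, \beta'-\beta''+df \qquad \mbox{with} \quad |f(x,y)| \leq C|x-y| .
$$
If $\|\psi\|$ is small, the graphs of $\phi_K^t|_U$ stay in this set. So for $x \in U$,
$$
S_K(x) \,=\, \int_0^1 \bigl( K_t-\beta(X_{K_t}) \bigr) (\phi_K^t(x))\, dt + f(x,\psi(x)) ,
$$
while $S_K=0$ outside~$U$. By~\eqref{e:parts} the first term has integral $(n+1)\Cal(K)$.
Therefore $Z(K) = -\int_U f(x,\psi(x))\,\omega^n$.
\end{proof}

The next example shows that for small Hamiltonians whose support is not contained in a ball, $Z$ can be large.

\begin{example} \label{ex:product}
Let $M = \Sigma \times M'$, where $\Sigma$ is a surface.
In a Darboux chart of~$\Sigma$ put $r=\frac 12 |z|^2$, and let $H=h(r)$, where $h \geq 0$ has support in a short interval $(0,r_1)$.
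The flow of~$H$ rotates each of the small discs $\{r < r_1\} \times \{{\rm pt}\}$, and it stays close to the identity however large $h$ is.
Up to a bounded term, the action function is $h-rh'$.
Since $\int (h-rh')\,dr = 2\int h\,dr$, we find that $Z(H)$ differs from $(n-1)\int_M H \omega^n$ by a bounded amount.
This is unbounded precisely when $n \geq 2$.
\end{example}

Such flows exist on every $M$ with $n \geq 2$.
By Donaldson's theorem \cite[Corollary~6]{Do96}, every closed symplectic manifold contains closed symplectic submanifolds of every even codimension.
Fix a closed connected symplectic submanifold $N \subset M$ of codimension~$2k$, where $1 \leq k \leq n-1$.
Choose a compatible Hermitian structure and a unitary connection on its symplectic normal bundle $\pi \colon E \to N$.
Let $\vartheta$ be the one-form on~$E$ that vanishes on horizontal vectors and restricts to
$\frac 12 \sum_i (x_i\,dy_i-y_i\,dx_i)$ on each fibre.
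The symplectic neighbourhood theorem identifies a neighbourhood of $N$ in~$M$ with a neighbourhood of the zero section of~$E$, with
$$
\omega \,=\, \pi^* (\omega|_N) + d\vartheta .
$$
Let $r(e)=\frac 12 |e|^2$, and let $R$ generate the circle action $e \mapsto \exp(i\theta)\, e$.
The form $\vartheta$ is invariant under this action and $\vartheta(R)=r$, so that $X_r=R$.

For small $u>0$ let $v(u)=\int_{\{r \leq u\}} \omega^n$.
Multiplying the fibres by $\sqrt u$ multiplies $\vartheta$ by~$u$.
Expanding $\omega^n$ we see that $v$ is a polynomial, $v(u)=v_ku^k+\dots+v_nu^n$ with $v_k>0$.
Hence $(uv')'/v' \to k$ as $u \to 0$. Fix $r_0>0$ such that
\begin{equation} \label{e:r0}
(uv')' \,\leq\, \bigl( n-\tfrac 12 \bigr)\, v' \quad \mbox{on } (0,r_0],
\end{equation}
such that $\{r \leq r_0\}$ is a proper compact subset of~$M$, and such that its fibre discs have diameter less than~$\rho$.
A {\it twist}\, is a function $H=h(r)$, extended by zero to~$M$, where $h \geq 0$ is smooth with compact support in~$(0,r_0)$.
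Its vector field is $h'(r)R$, so its flow preserves each fibre disc and the function~$r$.

\begin{lemma} \label{le:twist}
For a twist $H$, the number
$$
\zeta(H) \,:=\, (n+1)\int_M H\,\omega^n - \int_{\{r \leq r_0\}} \bigl( H-\vartheta(X_H) \bigr)\, \omega^n
$$
satisfies $\zeta(H) \geq \frac 12 \int_M H\,\omega^n$, and $|Z(tH)-t\,\zeta(H)| \leq C$ for all $t \in \RR$.
\end{lemma}

\begin{proof}
We have $\vartheta(X_H)=rh'(r)$. Integration by parts and~\eqref{e:r0} give
$$
\zeta(H) \,=\, \int_0^{r_0} (nh+uh')\,v'\,du \,=\, \int_0^{r_0} h\, \bigl( nv'-(uv')' \bigr)\,du
\,\geq\, \frac 12 \int_0^{r_0} h\,v'\,du .
$$
On each fibre disc~$D$ of $\{r \leq r_0\}$ the form $\vartheta$ is a primitive of~$\omega$.
As in the proof of Lemma~\ref{le:ball} we can write $\lambda = \vartheta'-\vartheta''+df$ on $D \times D$,
where $f$ vanishes on the diagonal and is bounded independently of~$D$.
Thus $S_{tH}$ differs from $t\,(H-\vartheta(X_H))$ by a function bounded by~$C$.
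\end{proof}


\section{Spectral numbers near the diagonal} \label{s:spectral}

We first recall the facts on generating functions that we need.
Let $B$ be a closed connected manifold, let $L \subset T^*B$ be the endpoint of an exact Lagrangian isotopy starting at the zero section,
and let $S \colon L \to \RR$ be a primitive of the canonical one-form.
By Sikorav's theorem~\cite{Si87}, $L$ has a generating function $F \colon B \times \RR^l \to \RR$ that is quadratic at infinity.
We add a constant so that on its fibrewise critical set, which is identified with~$L$, the function $F$ equals~$S$.
For each function $F$ quadratic at infinity and each non-zero $\alpha \in H^*(B;\ZZ_2)$, Viterbo~\cite{Vi92} defines a number $c(\alpha,F)$.
It is the infimum of those~$b$ for which the image of~$\alpha$ under the Thom isomorphism is non-zero in $H^*(\{F \leq b\},\{F \ll 0\};\ZZ_2)$.
Denote by~$\mu$ the class of top degree. The following properties are standard, see \cite{Vi92} and~\cite{Th99}.

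\begin{itemize}
\item[(G1)]
$c(\alpha,F)$ is a critical value of~$F$.
If $F$ generates $(L,S)$, then $c(\alpha,F)$ depends only on $(L,S)$, and it varies continuously along smooth families $(L_s,S_s)$.

\smallskip
\item[(G2)]
$|c(\alpha,F+f)-c(\alpha,F)| \leq \max|f|$ for every function $f$ on~$B$.

\smallskip
\item[(G3)]
$c(\alpha_1 \otimes \alpha_2, F_1 \oplus F_2) \geq c(\alpha_1,F_1)+c(\alpha_2,F_2)$, and $c(\mu,-F)=-c(1,F)$.

\smallskip
\item[(G4)]
If $X \subset B$ is a closed connected submanifold and $\alpha|_X \neq 0$, then $c(\alpha,F) \leq c(\alpha|_X, F|_{X \times \RR^l})$.
\end{itemize}

\noindent
Note that the critical values of $F|_{X \times \RR^l}$ are the values of~$S$ at the points where $L$ meets the conormal bundle of~$X$.

Now let $H$ be $\rho$-small, with time-one map~$\phi$.
The graphs $\gamma_t(M)$ form an exact Lagrangian isotopy in $W \subset T^*M$ from the zero section to the graph~$\Gamma_\phi$.
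We view $S_H$ as a primitive of~$\lambda$ on~$\Gamma_\phi$, choose a generating function $F_H$ of $(\Gamma_\phi,S_H)$, and set
$$
c_-(H) = c(1,F_H), \qquad c_+(H) = c(\mu,F_H) .
$$
If $\phi=\id$, then by (G1) both numbers are equal to the constant~$S_H$.

\begin{proposition} \label{p:triangle}
There is $\eps_1 \in (0,\frac \rho2)$ such that for all $\eps_1$-small $H$ and~$K$,
$$
c_-(K*H) \,\geq\, c_-(H)+c_-(K), \qquad c_+(K*H) \,\leq\, c_+(H)+c_+(K) .
$$
\end{proposition}

\begin{proof}
Let $\phi$ and $\psi$ be the time-one maps of $H$ and~$K$. We use the notation of Section~\ref{s:graph}.
By~\eqref{e:chart} we can choose $\eps_1$ such that the Lagrangian
$$
L \,=\, \Gamma_\phi \times \Gamma_\psi \times \Gamma_{\psi\phi} \,\subset\, W \times W \times W \,\subset\, T^*Q
$$
always lies in the neighbourhood~$\cN$ of Lemma~\ref{le:straight}.
It carries the primitive $S = S_H \oplus S_K \oplus -S_{K*H}$ of~$\lambda_Q$,
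and $(L,S)$ is generated by $F = F_H \oplus F_K \oplus -F_{K*H}$.
The intersection $L \cap \Delta^1$ is the iterated graph $\{(x,\phi(x),\psi\phi(x))\} \subset Y$. By~\eqref{e:add},
\begin{equation} \label{e:Sa}
S = a \quad \mbox{on } L \cap \Delta^1 .
\end{equation}

Let $F_s$ be a generating function of $\chi_s(L)$ for the primitive $(S+g_s) \circ \chi_s^{-1}$.
By Lemma~\ref{le:straight}\,(i), the points at which $\chi_s(L)$ meets the zero section
and the values of the primitive at these points do not depend on~$s$.
So all $F_s$ have the same set of critical values, which has measure zero by Sard's theorem.
By~(G1) we conclude that $c(\alpha,\pm F)=c(\alpha,\pm F_1)$ for all~$\alpha$.

The critical values of the restriction of $F_1$ over $\Delta^{\tot}$ are the numbers $S(w)+g_1(w)$ with $w \in L$ and $\chi_1(w) \in \nu^*$.
By Lemma~\ref{le:straight}\,(ii) and~\eqref{e:Sa}, all of them are zero.
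The class $\alpha = 1 \otimes 1 \otimes \mu \in H^*(Q;\ZZ_2)$ restricts to the top class of~$\Delta^{\tot}$.
Hence (G1) and~(G4) give
$$
c(\alpha,F) \leq 0 \qquad \mbox{and} \qquad c(\alpha,-F) \leq 0 .
$$
On the other hand, by~(G3),
\begin{align*}
c(\alpha,F) &\,\geq\, c_-(H)+c_-(K)-c_-(K*H), \\
c(\alpha,-F) &\,\geq\, -c_+(H)-c_+(K)+c_+(K*H) . \qedhere
\end{align*}
\end{proof}

\begin{lemma} \label{le:shift}
Let $O \subset M$ be a non-empty open set. There are $\eps_O, C_O>0$ such that
$$
|c_\pm(K)| \,\leq\, C_O\, \|\phi_K^1\|
$$
for every $\eps_O$-small Hamiltonian $K$ that vanishes on $[0,1] \times O$.
\end{lemma}

\begin{proof}
Write $\psi=\phi_K^1$, and choose an open ball $O_1$ whose closure lies in~$O$.
If $\eps_O$ is small, then by~\eqref{e:chart} every point $(x,\psi(x))=(q,p)$ of $\Gamma_\psi$ with $q \in O_1$ has $x \in O$.
At such a point $S_K=0$.

Choose a function $f$ on~$M$ all of whose critical points lie in~$O_1$, and scale it so that $|df| \geq 1$ outside~$O_1$.
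Let $b>C\|\psi\|$, with $C$ as in~\eqref{e:chart}.
The critical points of $F_K-bf$ correspond to the points $(q,p) \in \Gamma_\psi$ with $p=b\,df(q)$.
Since $|p|<b$, these have $q \in O_1$, and the critical value is $-bf(q)$.
By (G1) and~(G2) we obtain $|c_\pm(K)| \leq 2b \max|f|$. Now let $b$ decrease to~$C\|\psi\|$.
\end{proof}


\section{Proof of the failure of $C^0$-fragmentation} \label{s:proof}

We now prove Theorem~\ref{t:main}.
For each $U \in \cU$ fix a non-empty open set disjoint from~$U$, and fix one that is disjoint from $\{r \leq r_0\}$.
We shall apply Lemma~\ref{le:shift} to these finitely many sets only.

\medskip \noindent
{\bf Claim.}
{\it There is $\eps>0$ with the following property.
If $H$ is an $\eps$-small twist and $\phi_H^1 = \psi_m \cdots \psi_1$ is a $\cU$-fragmentation
with $\|\psi_j \cdots \psi_1\|<\eps$ for all~$j$, then}
\begin{equation} \label{e:claim}
\int_M H\,\omega^n \,\leq\, C \Bigl( 1+\sum_{j=1}^m \|\psi_j\| \Bigr) ,
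\end{equation}
{\it where $C$ depends neither on $H$ nor on the fragmentation.}

\medskip
Each $\psi_j$ is a quotient of two consecutive partial products, so $\|\psi_j\|<2\eps$.
For small $\eps$, Lemma~\ref{le:ball} provides Hamiltonians $K_1,\dots,K_m$ that generate $\psi_1,\dots,\psi_m$.
Put $K_{m+1}=-H$ and $\psi_{m+1}=\phi_H^{-1}$, and abbreviate
$$
G_j \,=\, K_j * \dots * K_1, \qquad \ell \,=\, \sum_{j=1}^{m+1} \|\psi_j\| .
$$
Every map in the flow of~$G_j$ has the form $\phi_{K_i}^t \psi_{i-1} \cdots \psi_1$.
Hence all $K_j$ and all~$G_j$ are $C\eps$-small, with $C$ independent of~$m$.
We fix $\eps \leq 1$ so small that Lemmas~\ref{le:add}, \ref{le:loop}, \ref{le:shift} and Proposition~\ref{p:triangle}
apply to $C\eps$-small Hamiltonians.

The Hamiltonian $G_{m+1}$ generates a loop. Let $s$ be its constant action, so that $c_\pm(G_{m+1})=s$.
Applying Proposition~\ref{p:triangle} to $G_j = K_j * G_{j-1}$ for each~$j$ we find
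$$
\sum_{j=1}^{m+1} c_-(K_j) \,\leq\, s \,\leq\, \sum_{j=1}^{m+1} c_+(K_j) .
$$
Each $K_j$ vanishes on one of the open sets fixed above, so $|s| \leq C\ell$ by Lemma~\ref{le:shift}.
Lemma~\ref{le:loop} now shows that
$$
|Z(G_{m+1})| \,=\, n|s|V \,\leq\, C\ell .
$$
By Lemma~\ref{le:add} and Lemma~\ref{le:ball},
$$
\Bigl| Z(G_{m+1}) - \sum_{j=1}^{m+1} Z(K_j) \Bigr| \leq C\ell
\qquad \mbox{and} \qquad
\sum_{j=1}^m |Z(K_j)| \leq C\ell .
$$
These three estimates give $|Z(-H)| \leq C\ell$. Together with Lemma~\ref{le:twist} we obtain
$$
\frac 12 \int_M H\,\omega^n \,\leq\, \zeta(H) \,\leq\, C(1+\ell) .
$$
Since $\|\psi_{m+1}\| < \eps \leq 1$, the claim follows.

\medskip
Given $\delta$ and $T$, choose $h \neq 0$ with support so close to~$0$ that all orbits of the twist $H=h(r)$ lie in fibre discs
of diameter less than $\min(\delta,\eps)$. Then (i) holds, and it continues to hold when we multiply $h$ by a positive constant.
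Choose this constant so large that $\int_M H\,\omega^n \geq C(1+T)$, with $C$ as in~\eqref{e:claim}.
Then (ii) follows from the claim. \qed


\section{Improvements} \label{s:improvements}

The partial products in Theorem~\ref{t:main} had to stay close to the identity because the action function was defined only near the diagonal.
When it can be defined globally, this restriction disappears. The first two items below prove Theorem~\ref{t:improved}.

\medskip \noindent
{\bf 1.}\
{\it Assume that $[\omega]$ and $c_1$ vanish on~$\pi_2(M)$, and let $H \neq 0$ be a twist with support sufficiently close to~$N$.
Then the least number of factors in a $\cU$-fragmentation of~$\phi_H^t$ tends to infinity as $t \to \infty$.}

\begin{proof}
The action of a contractible $1$-periodic orbit~$x$ of a Hamiltonian~$G$ is $\int_0^1 G_t(x(t))\,dt$
minus the symplectic area of a disc bounded by~$x$.
We use the following results of Schwarz~\cite{Sch00}.
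The set of actions of~$G$ is closed and nowhere dense.
It contains two numbers $e_\pm(G)$ that are invariant under reparametrization of time and $1$-Lipschitz for the norm $|G| = \int_0^1 \max|G_t|\,dt$.
Under concatenation, $e_+$ is subadditive and $e_-$ is superadditive.
If $G$ generates a loop, then all its orbits are contractible and have action $\Cal(G)/V$.

\smallskip
{\it Step 1: The numbers $e_\pm(K)$ are uniformly bounded for all $K$ that are supported in a ball of~$\cU$ or are real multiples of~$H$.}

We use Ostrover's argument~\cite{Os03}. Suppose that $K$ is supported in a compact set~$A$, and that $P$ is a Hamiltonian
such that $\phi_P^1 \phi_K^\tau$ has no fixed point in~$A$, for all $\tau \in [0,1]$.
Then the set of actions of $P * K|_{[0,\tau]}$ does not depend on~$\tau$.
Hence $e_\pm(P*K)=e_\pm(P)$, and so $|e_\pm(K)| \leq 2|P|$.

Let $P$ be a small multiple of a function without critical points on~$N$, so that $\phi_P^1$ has no fixed point on~$N$.
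If the support of~$H$ is close enough to~$N$, then $\phi_P^1$ moves each of its points farther than the flow of~$H$ ever does.
So the above applies to all multiples of~$H$, with the same~$P$.

If $K$ is supported in $U \in \cU$, put $K^{(u)}_t(x)=u^2K_t(x/u)$ for $u \in (0,1]$, in the coordinates of~$U$.
The actions of $K^{(u)}$ are those of~$K$ multiplied by~$u^2$. By continuity, $e_\pm(K^{(u)})=u^2e_\pm(K)$.
For some $u$ depending only on~$U$, the ball $u\overline U$ is displaced by some $\phi_P^1$.
Thus $|e_\pm(K)| \leq 2|P|/u^2$.

\smallskip
{\it Step 2: The mean action of the loop.}

Let $t>0$ and let $\phi_H^t = \psi_m \cdots \psi_1$ be a $\cU$-fragmentation.
Generate $\psi_j$ by any Hamiltonian~$K_j$ with compact support in~$U_j$, and put $K_{m+1}=-tH$.
Then $G = K_{m+1} * \dots * K_1$ generates a loop. Its orbits have action $s=\Cal(G)/V=e_\pm(G)$, and $|s| \leq C(m+1)$ by Step~1.

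Let $\beta_j$ be the standard primitive of~$\omega$ on~$U_j$, and let $\beta_{m+1}=\vartheta$.
The orbit of a point~$x$ consists of arcs $x_1,\dots,x_{m+1}$.
If $x_j$ is not constant, it lies in the ball~$U_j$ or, for $j=m+1$, in a fibre disc.
Let $y_j$ be the straight segment in this ball or disc with the same endpoints as~$x_j$.
These segments form a contractible polygon~$y$, and
$$
s \,=\, \sum_{j=1}^{m+1} \int_0^1 \bigl( K_j-\beta_j(X_{K_j}) \bigr)(x_j(\tau))\,d\tau
\,+\, \sum_{j=1}^{m+1} \int_{y_j} \beta_j \,-\, \operatorname{area}(y) ,
$$
where constant arcs contribute nothing to the terms containing~$\beta_j$.
The length of~$y$ is at most $C(m+1)$.
So $y$ lifts to a loop in a compact subset of the universal cover that depends only on~$m$,
and on this subset a fixed primitive of~$\omega$ is bounded.
The last two terms are therefore bounded by a number $C(m)$ that is independent of $t$ and~$x$.
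Integrating over $x \in M$, and using~\eqref{e:parts} and the definition of~$\zeta(H)$, we get
$$
\bigl| sV - (n+1)\Cal(G) - t\,\zeta(H) \bigr| \,\leq\, C(m)\, V .
$$
Since $\Cal(G)=sV$, it follows that $t\,\zeta(H) \leq \bigl( n\,C\,(m+1)+C(m) \bigr) V$.
As $\zeta(H)>0$, this bounds $t$ in terms of~$m$.
\end{proof}

\noindent
{\bf 2.}\
{\it Let $(M,\omega) = (\Sigma_1 \times \dots \times \Sigma_n, \omega_1+\dots+\omega_n)$ be a product of $n \geq 2$ closed surfaces of genus at least two.
There is a homogeneous quasimorphism $\bar q$ on $\Ham(M)$ that vanishes on $\Ham(U)$ for all simply connected open sets~$U$
and satisfies $\bar q(\phi_H^t) = t\int_M H\,\omega^n$ for the functions~$H$ of Example~\ref{ex:product} with $\Sigma=\Sigma_1$.}

\begin{proof}
By Moser's theorem we may assume that each $\omega_i$ is a constant multiple of a hyperbolic area form.
The form $\sigma=\omega_1-\omega_2$ satisfies $\sigma \wedge \omega^{n-1}=0$.
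Let $\widetilde M$ be the universal cover, a product of hyperbolic planes.
We replace $W$ by $\widehat W = (\widetilde M \times \widetilde M)/\pi_1(M)$, which retracts to its diagonal~$M$.

Let $\eta$ be a closed two-form on~$M$, and let $\beta$ be a primitive of its lift. Put
$$
\lambda_\eta \,=\, \beta'-\beta''+df, \qquad f(x,y)=\int_{[x,y]}\beta ,
$$
where $[x,y]$ is the geodesic segment. The form $\lambda_\eta$ does not depend on the choice of~$\beta$, and hence descends to~$\widehat W$.
It satisfies $d\lambda_\eta=\eta'-\eta''$ and pulls back to zero on the diagonal.
For $\eta=\sigma$ we take for $\beta$ the difference of the rotationally symmetric primitives of $\omega_1$ and~$\omega_2$
that vanish on the geodesics through a base point.
Then $f(x,y)$ is a difference of the areas of two hyperbolic triangles, so $f$ is bounded.

Given a Hamiltonian~$K$, lift its flow to~$\widetilde M$, let $\gamma_t \colon M \to \widehat W$ be the graph of the lift, and define
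$$
q(K) \,=\, \int_M \int_0^1 \lambda_\sigma \bigl( \dot\gamma_t(x) \bigr)\, dt\; \omega^n
\,=\, \int_{[0,1] \times M} \gamma^* \bigl( \lambda_\sigma \wedge (\omega')^n \bigr) .
$$
We claim that $q(K)=0$ if $K$ generates a loop.
In this case the lifted flow ends at a central deck transformation, hence at the identity, and so $\gamma_1=\gamma_0$.
Consider the forms
$$
\xi \,=\, \sigma'' \wedge \sum_{i=0}^{n-1} (\omega')^i \wedge (\omega'')^{n-1-i},
\qquad
\Theta \,=\, \lambda_\sigma \wedge (\omega')^n + \lambda_\omega \wedge \xi .
$$
We have $d\Theta = -\sigma'' \wedge (\omega')^n + \sigma'' \wedge \bigl( (\omega')^n-(\omega'')^n \bigr) = 0$.
Since $\Theta$ has degree $2n+1$, it is exact, and $\int \gamma^*\Theta=0$.
The closed form $\gamma^*\xi$ restricts to $n\,(\phi_K^t)^*(\sigma \wedge \omega^{n-1})=0$ on each slice $\{t\} \times M$.
Formula~\eqref{e:trace} holds with $\lambda_\omega$ in place of~$\lambda$, so Stokes' theorem gives $\int \gamma^*(\lambda_\omega \wedge \xi)=0$.
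This proves the claim. It follows that $q(K)$ depends only on~$\phi_K^1$, so $q$ is a function on~$\Ham(M)$.

For $\lambda_\sigma$, the role of the function~$a$ is played by $f(x,y)+f(y,z)-f(x,z)$, which is invariant under deck transformations and bounded.
The computation in Lemma~\ref{le:add} therefore shows that $|q(\psi\phi)-q(\psi)-q(\phi)| \leq C$.
Let $\bar q(\phi)=\lim_{j \to \infty} q(\phi^j)/j$ be the homogenization of the quasimorphism~$q$.

If $K$ has compact support in a simply connected open set~$U$, we identify $U$ with one of its lifts. Then
$$
q(K) \,=\, -\int_0^1 \!\! \int_U \beta(X_{K_t})\,\omega^n\,dt + \int_U f(x,\phi_K^1(x))\,\omega^n .
$$
The first term vanishes by~\eqref{e:parts}, because $d\beta \wedge \omega^{n-1}=0$.
So $q$ is bounded on the group $\Ham(U)$, and $\bar q$ vanishes on it.

Finally, the orbits of a function $H=h(r)$ as in Example~\ref{ex:product} lie in discs on which $\sigma=\omega_1$.
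As in Lemma~\ref{le:twist}, $q(tH)$ differs by a bounded amount from $-t\int_M rh'(r)\,\omega^n = t\int_M H\,\omega^n$.
\end{proof}

A product of $m$ elements on which $\bar q$ vanishes has $|\bar q| \leq Cm$.
So the number of factors with simply connected supports that are needed for $\phi_H^t$ grows at least linearly in~$t$,
although the whole flow is as close to the identity as we please. This completes the proof of Theorem~\ref{t:improved}.
It also shows that the continuity criterion for quasimorphisms from~\cite{EPP12} does not extend to higher dimensions.

\medskip \noindent
{\bf 3.}\
We end with three cases that our method does not reach.
For simply connected~$M$ we do not know whether the number of factors is bounded near the identity when their size is unrestricted.
We do not know whether $C^0$-fragmentation holds for compactly supported maps of a ball in~$\RR^{2n}$,
which contains no closed symplectic submanifold of positive dimension.
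And since $Z$ is not $C^0$-continuous, our results do not decide whether every Hamiltonian homeomorphism
is a product of Hamiltonian homeomorphisms supported in balls.


\end{document}
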